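\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\HFK}{\widehat{HFK}}

\title{Floer simple knots and Berge knots on the trefoil fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove the Berge conjecture for a two-parameter family of homology classes whose Berge knots have unbounded hyperbolic volume. For coprime integers $r,s$ with $s\ge 2$ and $r>2s$, consider the Berge knot of slope $r/s$ on the fiber of the trefoil and its lens space surgery of order $r^2+rs+s^2$. We show that the surgery dual is the only Floer simple knot in its homology class, as conjectured by Baker, Grigsby and Hedden. No assumption is made on bridge number or tunnel number. The proof embeds the knot complement in a rational symplectic 4-manifold and uses a ruling by holomorphic spheres to construct a ribbon concordance.
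\end{abstract}
\maketitle

\section{Introduction}

This paper is about the knots in lens spaces with the smallest possible knot Floer homology. A knot in a lens space of order $p$ is called \textbf{Floer simple} if its group $\HFK$ is $\Z^p$. It is called \textbf{simple} if it is the union of two arcs, one in each meridian disk of the standard genus one Heegaard diagram. Every homology class contains exactly one simple knot, and simple knots are Floer simple.

\begin{conjecture}[\cite{BGH,Hed}]\label{conj}
Every Floer simple knot in a lens space is simple.
\end{conjecture}

Berge \cite{Ber} constructed twelve families of knots in $S^3$ with integral lens space surgeries, now called \textbf{Berge knots}. The \textbf{Berge conjecture} asserts that there are no other examples. The dual knot of any such surgery is Floer simple \cite{Hed,Ras,Gre}, and it is simple exactly when the surgery comes from Berge's construction. Hence Conjecture \ref{conj} implies the Berge conjecture, one homology class at a time.

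The algebraic side of these conjectures is well understood. Greene \cite{Gre} showed that every lens space surgery has the same lens space and dual homology class as a surgery on a Berge knot. A Floer simple knot has the same genus as the simple knot in its class by Ni and Wu \cite{NW}, and the same Alexander gradings by Ye \cite[Theorem 1.6]{Ye}. The known results that identify a hyperbolic knot itself require it to be small in some sense. Baker \cite{Bak06} treated slopes $p\ge 4g-1$, where $g$ is the genus. Hedden \cite{Hed} treated $(1,1)$ knots, Li, Moriah and Pinsky \cite{LMP} treated tunnel number one knots, and Schmalian and Sivek \cite{SS} treated $g\le5$. See \cite{GLL} for recent work on the analogous problem in $S^1\times S^2$.

We consider classes at the opposite extreme, where $p/g$ tends to $2$. For coprime positive integers $r>s$, let $K_{r,s}$ be the Berge knot of type VII with slope $r/s$ on the fiber of the trefoil, denoted by $k^+(r,s)$ in \cite{ST}. Its surgery slope and its genus are
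\begin{equation}\label{pg}
p=r^2+rs+s^2,\qquad g=\frac{p+1}{2}-(r+s).
\end{equation}
Let $L_{r,s}=S^3_p(K_{r,s})$ and let $K^*_{r,s}\subset L_{r,s}$ be the dual knot, which is simple.

\begin{theorem}\label{main}
Suppose $s\ge2$ and $r>2s$. Then every Floer simple knot in $L_{r,s}$ that is homologous to $K^*_{r,s}$ is isotopic to $K^*_{r,s}$.
\end{theorem}

\begin{corollary}\label{berge}
Suppose $s\ge2$ and $r>2s$. Let $K\subset S^3$ be a knot. If there is an orientation-preserving diffeomorphism $S^3_p(K)\to L_{r,s}$ sending the class of the dual knot to $\pm[K_{r,s}^*]$, then $K$ is isotopic to $K_{r,s}$. In particular, if $p$ is a prime power, then $p$ is a characterizing slope for $K_{r,s}$.
\end{corollary}

Baker \cite{Bak08} showed that $K_{r,s}$ is hyperbolic with arbitrarily large volume when $r/s$ has a long continued fraction with large entries. These knots satisfy our hypothesis. When the pairs $(r,s)$ are ordered by $p$, about $64\%$ of them satisfy it. We do not prove the full conjectures: the argument does not cover $s<r<2s$ (see Remark \ref{why}), or the other Berge types.

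The proof of Theorem \ref{main} has two parts. In Section \ref{s3} we define knots $T_e\subset S^3$, obtained from the torus knot $T(r,r+s)$ by a full twist on $s$ strands. The position of the twist depends on an arc $e$, and for a \emph{radial} arc we get the usual twisted torus knot. Ribbon cobordisms are defined in Subsection \ref{ssr}.

\begin{proposition}\label{ribbon}
For any knot as in Theorem \ref{main}, there is an arc $e$ and a ribbon cobordism from the complement of $T_e$ to the complement of the knot, which carries the slope $p$ to the lens space slope.
\end{proposition}

\begin{proposition}\label{radial}
If $S^3_p(T_e)$ is a lens space, then $e$ is radial.
\end{proposition}

The theorem then follows from Gordon's rigidity of ribbon concordances between fibered knots \cite{Gor}. Baker \cite{Bak16} used the same rigidity to study tight fibered knots.

Proposition \ref{ribbon} is the main step. A fibered Floer simple knot supports tight contact structures on both orientations of the lens space \cite{HP}. We fill both and join the fillings by a neck, which is a surface bundle over an annulus. The result contains a symplectic sphere of square zero, so it is a rational surface by McDuff's theorem \cite{McD}. The construction is a version of the caps of Gay \cite{Gay} and Eliashberg \cite{Eli}, and the use of holomorphic spheres in it is in the spirit of \cite{EG,GSt}.

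The difficulty is that these contact structures are not universally tight in general \cite{Cor}. Accordingly, the spheres in the filling cannot all be holomorphic at once. We deform between two almost complex structures, each of which makes all but one of them holomorphic, and follow two exceptional spheres that cross the neck. A degree count shows that they cut out parallel braids. Pressing these braids together forces a whole disk of holomorphic spheres to cross the neck in the simplest way. This disk sweeps out a blown-up 4-ball with a knot $T_e$ in its boundary.

\textit{Organization}.\quad Section \ref{s2} collects facts about Floer simple knots and ribbon cobordisms. Section \ref{s3} proves Proposition \ref{radial}. Sections \ref{s4} and \ref{s5} construct the two fillings and the rational surface. Section \ref{s6} produces the parallel braids. Section \ref{s7} proves Proposition \ref{ribbon}, Theorem \ref{main} and Corollary \ref{berge}.

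\section{Preliminaries}\label{s2}

Throughout, $r$ and $s$ are coprime with $s\ge2$ and $r>2s$, the integers $p$ and $g$ are given by (\ref{pg}), and $L=L_{r,s}$. Note that $p$ is odd and that $r/s$ is a root of $t^2+t+1$ in $\Z/p$. Manifolds are smooth and oriented. Homology has integer coefficients unless stated otherwise. The complement of a knot means the complement of an open tubular neighborhood.

By \cite[Section 5]{ST}, the knot $K_{r,s}$ is fibered of genus $g$, and the cores of the two Heegaard solid tori of $L$ represent
\begin{equation}\label{cores}
\pm(r/s)[K_{r,s}^*]\quad\text{and}\quad\pm(s/r)[K^*_{r,s}].
\end{equation}

\subsection{Floer simple knots}

Floer simple knots in L-spaces are defined in the same way as in lens spaces.

\begin{theorem}[{\cite[Theorems 1.1 and 2.3, Proposition 5.1]{NW}}]\label{niwu}
Let $K$ be a knot in a rational homology sphere $Y$. Let $F$ be a minimal genus rational Seifert surface, whose boundary meets the meridian $k$ times. Then
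\[1-\frac{\chi(F)}{k}\ \ge\ \max_{\mathfrak s}\big(d(Y,\mathfrak s+{\rm PD}[K])-d(Y,\mathfrak s)\big).\]
If $Y$ is an L-space and $K$ is Floer simple, then equality holds. If moreover the complement of $K$ is irreducible and has first homology $\Z$, then it is fibered.
\end{theorem}

For the last statement, note that $\HFK$ has rank at most one in each Alexander grading.

From now on, $K^*\subset L$ is a Floer simple knot homologous to $K_{r,s}^*$, and $M$ is its complement.

\begin{lemma}\label{input}
The manifold $M$ is the complement of a fibered knot $K$ of genus $g$ in an integral homology sphere $Y$ with $Y_p(K)=L$. Moreover, the following hold.
\begin{enumerate}[(i)]
\item The rational open books of $K^*$ in $L$ and in $-L$ support tight contact structures.
\item The monodromy of $K$ has an area-preserving representative without interior fixed points.
\end{enumerate}
\end{lemma}
\begin{proof}
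The class $[K^*]$ generates $H_1(L)$, so $M$ is irreducible and $H_1(M)\cong\Z$. By Theorem \ref{niwu}, it is fibered of genus $g$. The existence of the integral surgery $Y$ depends only on the self-linking number of $[K^*]$.

By \cite[Theorem 1.1]{HP}, the invariant of the contact structure supported by a rational open book \cite{BEV} is the image in $\widehat{HF}$ of the extremal generator of $\HFK$. For a Floer simple knot this image is nonzero. This proves (i).

Since $K^*$ is Floer simple and $2g-1<p$, the manifold $Y$ is an L-space \cite[Section 4]{Ras}. Hence $\HFK(Y,K)$ has rank at most one in each Alexander grading, by the argument of \cite[Theorem 1.2]{OS}. By \cite[Theorem 1.2]{GS}, a fibered knot of positive genus in a homology sphere whose $\HFK$ has rank at most one in grading $1-g$ satisfies (ii); see also \cite{Ni}.
\end{proof}

Let $\mu$ and $\lambda$ be the meridian and the Seifert longitude of $K$, and let $F$ be the fiber. Then $L$ is the filling of $M$ along $p\mu+\lambda$.

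\subsection{Ribbon cobordisms}\label{ssr}

\begin{definition}
Let $M_0$ and $M_1$ be compact connected 3-manifolds, either both closed or both with torus boundary. A \textbf{ribbon cobordism} from $M_0$ to $M_1$ is a compact integral homology cobordism $Z$, a product between the boundary tori, such that $(Z,M_0)$ has the homotopy type of a relative CW complex of dimension at most two. We allow infinitely many cells.
\end{definition}

A ribbon cobordism between manifolds with torus boundary induces one between corresponding Dehn fillings. The next lemma is due to Gordon \cite{Gor}; see also \cite{DLVW}. We recall the proof because our definition is homotopical.

\begin{lemma}\label{gordon}
Let $Z$ be a ribbon cobordism from $M_0$ to $M_1$.
\begin{enumerate}[(i)]
\item The map $\pi_1(M_1)\to\pi_1(Z)$ is surjective and $\pi_1(M_0)\to\pi_1(Z)$ is injective.
\item Suppose each $M_i$ has torus boundary, has $H_1(M_i)\cong\Z$, and is fibered of genus $g_i$, where $g_0\ge\max(g_1,1)$. Then both maps in (i) are isomorphisms, and the identification of the boundary tori extends to a diffeomorphism $M_0\to M_1$.
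\end{enumerate}
\end{lemma}
\begin{proof}
With coefficients in the group ring of $\pi_1(Z)$, we have $H_1(Z,M_1)\cong H^3(Z,M_0)=0$. This gives surjectivity. The group $\pi_1(Z)$ is obtained from $\pi_1(M_0)$ by adding generators and relations. The exponent sum vectors of the relations are linearly independent since $H_2(Z,M_0)=0$. Any finite subsystem of such equations over a finite group is solvable in a larger group \cite{GR}. Since $\pi_1(M_0)$ is residually finite, injectivity follows.

For (ii), let $\widetilde Z$ be the infinite cyclic cover and let $F_1$ be the fiber of $M_1$. By Milnor duality \cite{Mil}, the rational homology of $\widetilde Z$ satisfies the duality of a compact 3-manifold with connected boundary of genus $g_0+g_1$. So the image of $H_1(\partial\widetilde Z;\Q)$ in $H_1(\widetilde Z;\Q)$ has dimension $g_0+g_1\ge 2g_1$. By (i), the map $\pi_1(F_1)\to\pi_1(\widetilde Z)$ is surjective. Therefore $H_1(F_1;\Q)\cong H_1(\widetilde Z;\Q)$ and $H_2(\widetilde Z;\Q)=0$. The rational version of Stallings' theorem \cite{Sta} shows that the free group $\pi_1(F_1)$ injects. Thus $\pi_1(M_1)\cong\pi_1(Z)$. The resulting injection $\pi_1(M_0)\to\pi_1(M_1)$ is an isomorphism on peripheral subgroups. By \cite{Wal}, it is induced by a covering of degree one.
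\end{proof}

\section{Twisted torus knots}\label{s3}

Write the complement of a Hopf link in $S^3$ as $T^2\times I$, and let $T=T(r,r+s)$ lie on the middle torus. Let $A\subset T^2\times I$ be the vertical annulus of slope $(1,1)$. It meets $T$ in $s$ points. Let $e\subset A-T$ be an embedded arc joining the two components of $\partial A$. Cutting $A$ along $e$ and shrinking it slightly, we get a disk that meets $T$ in $s$ points. Let $c$ be its boundary, and let $T_e$ be the result of a positive full twist of $T$ along this disk.

The complement of $T$ in $T^2\times I$ is $\Sigma\times S^1$, where $\Sigma$ is a pair of pants and the circle fibers are parallel to $T$. The punctured annulus is an $s$-fold cover of $\Sigma$. The \textbf{seam} of $\Sigma$ is the embedded arc joining the two boundary components that come from the Hopf link. We call $e$ \textbf{radial} if it is isotopic to a lift of the seam. All radial arcs give the same knot $T_e$. It is the closure of a positive braid with $r$ strands and $(r-1)(r+s)+s(s-1)$ crossings, so it is fibered of genus $g$.

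The cobordism in the next proof is an analogue of Miyazaki's concordance between a band sum and a connected sum \cite{Miy}.

\begin{proof}[Proof of Proposition \ref{radial}]
Let $Y_0=S^3_{r(r+s)}(T)$. It is the connected sum of lens spaces of orders $r$ and $r+s$, and the components of the Hopf link are cores of the two summands. Their complement in $Y_0$ is a connected sum $V_1\#V_2$ of solid tori. Projection along the circle fibers identifies
\[\pi_1(V_1\#V_2)=\pi_1(\Sigma)=\langle a,b\rangle,\]
where $a$ and $b$ generate $\pi_1(V_1)$ and $\pi_1(V_2)$ and are based along the seam. The arc $e$ determines an element $w$ of this free group, well defined as a double coset $\langle a\rangle w\langle b\rangle$. It suffices to show that $w\in\langle a\rangle\langle b\rangle$. Indeed, then $e$ is homotopic, and hence isotopic, to a lift of the seam.

The knot $c\subset Y_0$ is the band sum of the two cores along $e$. Let $N_1$ be its complement. Since $c$ generates $H_1(Y_0)$, the manifold $N_1$ is irreducible and $H_1(N_1)\cong\Z$. The band gives a pair of pants in $Y_0\times I$, with one saddle, from the two cores to $c$. Take the complement of this surface and attach a 3-handle along the essential sphere in $V_1\#V_2$. The result is a cobordism $Z$ from
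\[N_0=V_1\cup(\text{pair of pants}\times S^1)\cup V_2\]
to $N_1$. Here $N_0$ is Seifert fibered over the disk with singular fibers of orders $r$ and $r+s$. Its regular fiber is the meridian of the cores.

Up to homotopy, $Z$ is obtained from $N_0$ by attaching a 1-cell, dual to the sphere, and a 2-cell, coming from the saddle. The 2-cell runs over the 1-cell algebraically once, because the band joins the two sides of the sphere. So $Z$ is a ribbon cobordism. With suitable orientations of $a$ and $b$,
\[\pi_1(Z)=\langle a,b\mid a^r=wb^{r+s}w^{-1}\rangle,\]
and the regular fiber of $N_0$ represents $a^r$.

Since $p=r(r+s)+s^2$, the lens space $S^3_p(T_e)$ is a Dehn filling of $N_1$. So $N_1$ has two L-space fillings. By \cite{RR}, it has an interval of L-space slopes, and for a slope in the interior the core of the filling is Floer simple. Fix such a slope. The corresponding fillings of $N_0$ and $N_1$ are homology cobordant, by a cobordism in which the two cores are homologous. Hence the right-hand sides in Theorem \ref{niwu} agree. It follows that $N_1$ is fibered, with genus at most that of $N_0$.

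By Lemma \ref{gordon}, the map $\pi_1(N_0)\to\pi_1(Z)$ is an isomorphism. Thus $a^r$ is central in $\pi_1(Z)$, and so $a^r=b^{r+s}$ in this group. Conversely, the relation $a^r=b^{r+s}$ implies $a^r=wb^{r+s}w^{-1}$. The words $a^rwb^{-(r+s)}w^{-1}$ and $a^rb^{-(r+s)}$ therefore have the same normal closure in the free group. By Magnus' theorem \cite{Mag}, they are conjugate up to inversion. Comparing cyclically reduced lengths gives $w\in\langle a\rangle\langle b\rangle$.
\end{proof}

\section{Two fillings}\label{s4}

\subsection{Lattices}

Consider the minimal normal crossing resolution of the cusp $y^r=x^{r+s}$. Let $m_1,\dots,m_n$ be its multiplicities. Let $E_i$ and $D_i$ be the classes of the total and the proper transform of the $i$-th exceptional curve. The resolution is toric. The curve $D_i$ corresponds to a primitive vector $(a_i,b_i)$, and the curves form a chain when ordered by slope. Since $r>2s$, we have $(m_1,m_2,m_3)=(r,s,s)$, and the first three vectors are $(1,1)$, $(1,2)$, $(2,3)$. The last vector is $(r,r+s)$. The chain is
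\[D_1,\dots,D_n,\dots,D_3,D_2,\]
where $D_1=E_1-E_2-E_3-\cdots$, $D_2=E_2-E_3$ and $D_n=E_n$. For $i<n$ we have $D_i^2\le-2$.

Add one more class $E_0$ with $m_0=s$. Let $\Gamma$ be the lattice with orthogonal basis $E_0,\dots,E_n$ and $E_i^2=-1$. Put
\[m=\sum_{i=0}^nm_iE_i,\qquad D_0=E_2-E_0.\]
Then $D_0\cdot D_1=1$, $D_0\cdot D_2=-1$, and $D_0\cdot D_i=0$ for $i\ge3$. So the basis $D_0,\dots,D_n$ forms a cycle. We have $m\cdot D_n=-1$ and $m\cdot D_i=0$ for $i<n$. Deleting $D_n$ leaves a chain that is a basis of $m^\perp$. Let $W$ be the corresponding linear plumbing of spheres.

Similarly, resolve the cusp $y^s=x^r$. This takes $n'=n-1$ blow-ups, and we use the notation $m'_j$, $E'_j$, $D'_j$, $(a'_j,b'_j)$. Let $\Gamma'$ be the lattice with orthogonal basis $H,E'_1,\dots,E'_{n'}$, where $H^2=1$. Put
\[m'=(r+s)H-\sum_{j\ge1} m'_jE'_j,\qquad D'_0=H-\sum_{j\ge1}(a'_j+b'_j)D'_j.\]
The last sum is the exceptional part of the divisor of $xy$. Hence $D'_0$ has intersection number one with the two ends of the resolution chain, and zero with its other members. Since $s\ge2$, neither end is $D'_{n'}$. Again we get a basis that forms a cycle, with $m'\cdot D'_{n'}=1$, and deleting $D'_{n'}$ leaves a basis of $(m')^\perp$. Let $W'$ be the corresponding linear plumbing.

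Define a homomorphism $c$ on both lattices by $c(E_i)=c(E'_j)=1$ and $c(H)=3$. The multiplicities of a cusp $y^u=x^v$ have sum $u+v-1$, and their squares have sum $uv$. Thus
\begin{equation}\label{num}
m^2=-p,\quad c(m)=p-2g,\qquad (m')^2=p,\quad c(m')=p+2-2g.
\end{equation}
With $q=\lfloor r/s\rfloor$, the ends of the second chain correspond to $(1,1)$ and $(1,q+1)$, so
\begin{equation}\label{mixed}
(D'_0)^2=-(q+3),\qquad c(D'_0)=1-q.
\end{equation}

Let $V$ be the trace of the $p$-surgery, a cobordism from $Y$ to $L$.

\begin{lemma}\label{glue}
There are identifications $\partial W=L$ and $\partial W'=-L$ such that
\[H_2(W\cup -V)=\Gamma,\qquad H_2(V\cup W')=\Gamma',\]
and such that any prescribed generators of $H_2(-V)$ and $H_2(V)$ become $m$ and $m'$.
\end{lemma}
\begin{proof}
Pairing with $m$ identifies $H_1(\partial W)=\Gamma/(m^\perp\oplus\Z m)$ with $\Z/p$. Let $\kappa$ be the image of $D_n$. The projection of $D_n$ to $m^\perp\otimes\Q$ has square $1/p$ modulo $\Z$. So $\kappa$ has the same self-linking number as $[K^*]\in H_1(L)$.

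The meridian of an end sphere $D_i$ of the plumbing is a core of $\partial W$. Its class is $\pm\kappa$ times the coefficient of $D_i$ in $m$. For $i\ge1$, this coefficient is
\[\min\big((r+s)a_i,\,rb_i\big)+s(b_i-a_i).\]
For the neighbor of $D_n$ with $rb_i-(r+s)a_i=1$, it equals $ra_i+sb_i\equiv s/r\pmod p$.

An oriented lens space with a chosen core is determined by its order and the self-linking number of the core. By (\ref{cores}), there is an orientation-preserving diffeomorphism $\partial W\to L$ sending $\kappa$ to $\pm[K^*]$. Both signs occur, since $L$ has an involution acting by $-1$ on homology. Gluing by the one with the appropriate sign recovers the overlattice $\Gamma$ of $m^\perp\oplus\Z m$ with the prescribed generator.

The argument for $W'$ is the same, using
\begin{equation}\label{mprime}
m'=(r+s)D'_0+\sum_{j\ge1}\big((r+s)(a'_j+b'_j)-\min(ra'_j,sb'_j)\big)D'_j.
\end{equation}
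For the neighbor of $D'_{n'}$ with $sb'_j-ra'_j=1$, the coefficient is $sa'_j+(r+s)b'_j\equiv -s/r\pmod p$.
\end{proof}

Note that the coefficient of $D'_{n'}$ in (\ref{mprime}) is $p$.

\subsection{Symplectic structures}

We use the same letter for a sphere and its homology class. Two symplectic surfaces that meet transversely and positively can be made to meet orthogonally by a small isotopy \cite[Lemma 2.3]{Gom}. We do this whenever it is convenient.

\begin{lemma}\label{left}
The plumbing $W$ is a strong symplectic filling in which $D_0,\dots,D_{n-1}$ are symplectic spheres. Their intersections are positive, except for that of $D_0$ and $D_2$. In particular $c_1(W)=c$.
\end{lemma}
\begin{proof}
Let the circle rotate the fibers of $\mathbb{CP}^1\times\mathbb{CP}^1\to\mathbb{CP}^1$, with fixed sections $Q_-$ and $Q_+$. Blow up the points of $Q_+$ over $-1,0,1$. Let $O_0,O_2,O_3$ be the proper transforms of these three fibers, in this order. Now make further blow-ups at fixed points over $\pm1$, away from $O_0$ and $O_3$, until these two fibers, read from $Q_-$, begin with
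\[O_0,\ D_1,\ \dots\qquad\text{and}\qquad O_3,\ D_3,\ \dots,\]
running through the two chains that remain when $D_0$ and $D_2$ are deleted from the plumbing. This is possible because all $D_i^2\le-2$: the corresponding toric rays stay in an open half-plane, and can be completed to a regular fan. We arrange that each of the two fibers has at least one further component. The components after this one form the \emph{tail} of the fiber.

Choose an invariant K\"ahler form for which $O_0,O_2,O_3$ have equal areas. Their upper fixed points have weights $(1,-1)$ and lie on one level of the moment map. The orbits in this level over arcs from $-1$ to $0$ and from $0$ to $1$ sweep out Lagrangian spheres. Orient them in the classes
\[D_0=O_0-O_2,\qquad D_2=O_3-O_2.\]
They meet $D_1$, each other, and $D_3$ only at the three fixed points, and $D_0\cdot D_1=D_2\cdot D_3=1$ and $D_0\cdot D_2=-1$.

Let $\mathcal A$ be the union of $Q_\pm$, the fiber over $\infty$, and the two tails. In the orbit space of the complement of $\mathcal A$, the spheres $D_i$ project to an arc. The complement of a regular neighborhood of this arc is $S^2\times[0,1)$, in which the exceptional orbits lie along two product arcs. So the complement of $\mathcal A$ is the interior of $W$.

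The divisor $\mathcal A$ is connected and its intersection form has a positive eigenvalue. By the Perron--Frobenius theorem, some divisor with positive coefficients on all components of $\mathcal A$ is positive on each of them. Its line bundle has a metric with positive curvature near $\mathcal A$. Hence the complement of a small neighborhood of $\mathcal A$ has strictly pseudoconvex boundary, and $W$ is a weak filling. Since $\partial W$ is a rational homology sphere, the form can be modified near the boundary to give a strong filling \cite{Eli}. Finally, add a small closed 2-form, supported in the interior, that is positive on $D_0$ and $D_2$; compare \cite[Lemma 1.6]{Gom}. The formula for $c_1$ is the adjunction formula.
\end{proof}

\begin{lemma}\label{right}
The plumbing $W'$ is a strong symplectic filling with $c_1(W')=c$, in which $D'_1,\dots,D'_{n'-1}$ are symplectic spheres meeting positively.
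\end{lemma}
\begin{proof}
Realize the chain by Legendrian unknots with $tb=(D'_j)^2+1$ and $rot=c(D'_j)$. For $j=0$ this is possible by (\ref{mixed}). The resulting Stein domain is obtained from the Stein domains of the two chains on either side of $D'_0$ by attaching a 1-handle and a 2-handle. On these two chains, $c$ satisfies the adjunction formula. Tight contact structures on a lens space are determined up to isotopy by their spin$^c$ structures \cite{Hon}. So we may replace the two subdomains by the minimal resolutions of the corresponding cyclic quotient singularities before attaching the handles.
\end{proof}

\section{A rational surface}\label{s5}

\subsection{Construction}

Attach an infinite collar to $F$, with coordinates $(y,\psi)$, where $\psi\in\mathbb R/\Z$ and the area form is $dy\wedge d\psi$. Normalize $y$ to be the enclosed area. Extend the map in Lemma \ref{input}(ii) over the collar so that it preserves area, is the identity for $y\ge y_0$, and represents the monodromy of $K$. Let $M_\infty$ be its mapping torus, with fibration $\theta\colon M_\infty\to\mathbb R/\Z$ and closed 2-form $\Omega$ induced by the area form. Since $H^2(M)=0$, we can write $\Omega=d\beta$, with $\beta=y\,d\psi$ for $y\ge y_0$.

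Give $\mathbb R\times M_\infty$ the symplectic form
\[\omega=dx\wedge d\theta+\Omega.\]
The region $y\ge y_0$ is toric with moment map $(x,y)$, and the $\theta$- and $\psi$-circles are $\mu$ and $\lambda$. Fix $x_-\ll0\ll x_+$. Perform the symplectic cut along a tall convex polygonal line whose edges, from left to right, have outward normals
\[(-p,-1),\quad(-1,0),\quad(0,1),\quad(1,1),\ \dots,\ (p-1,1),\quad(p,1).\]
Choose the first and last edges on lines through $(x_-,0)$ and $(x_+,0)$, respectively. Over an edge with normal $(u,v)$, the circles $u\mu+v\lambda$ are collapsed. Consecutive normals form a basis of $\Z^2$, so the cut is smooth. Over the edges other than the first and last, we get a chain of symplectic spheres
\[C,\ \sigma,\ \tau_1,\dots,\tau_{p-1},\qquad C^2=-p,\quad\sigma^2=-1,\quad\tau_j^2=-2.\]

The primitives $\beta+(x-x_\mp)\,d\theta$ of $\omega$ extend over the first and the last edge, respectively. For a large constant $k$, they restrict to contact forms on $\{x=x_-+k\}$ and $\{x=x_+-k\}$ in the region $y\le y_0$. Continue these hypersurfaces to the first and the last edge, along curves on which $y$ increases and which are transverse to the rays from $(x_\mp,0)$. Let $X_M$ be the region between them. It has two concave boundary components. As contact manifolds, the left one is $L$ and the right one is $-L$. On both, $\omega$ is positive on the pages and the contact form is positive on the binding. So the contact structures are those in Lemma \ref{input}(i).

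The part of $X_M$ with $|x|\le\ell$ is $[-\ell,\ell]\times\hM$, where $\hM$ is the $\lambda$-filling of $M$. We call it the \textbf{neck}. It can be made arbitrarily long. The map
\[f=(x,\theta)\colon[-\ell,\ell]\times\hM\to[-\ell,\ell]\times S^1\]
is a bundle with closed fiber $\hF$ of genus $g$. The sphere $\sigma$ meets the neck in a section. The sphere $C$ lies to the left of the neck and the spheres $\tau_j$ lie to the right.

Let $X=W\cup X_M\cup W'$, glued as in Lemma \ref{glue}. A copy of $Y$, ending on the edge of $C$, splits $X_M$ into $-V$ and a $p$-fold blow-up of $V$. Put $\epsilon_j=\sigma+\tau_1+\dots+\tau_{j-1}$. Choosing the generators in Lemma \ref{glue} appropriately, we have an orthogonal decomposition
\begin{equation}\label{classes}
H_2(X)=\Gamma\oplus\Gamma'\oplus\langle\epsilon_1,\dots,\epsilon_p\rangle,\qquad \hF=m'-\sum_j\epsilon_j,\qquad C=\hF-m.
\end{equation}

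\begin{lemma}\label{closed}
The symplectic structures on $W$, $X_M$ and $W'$ glue, after rescaling and inserting collars. The manifold $X$ contains a symplectic sphere of square zero in the class $S=m'-m$.
\end{lemma}
\begin{proof}
Extend $c$ to $H_2(X)$ by $c(\epsilon_j)=1$. By (\ref{num}), we have $c(\hF)=2-2g$ and $c(C)=2-p$. So $c$ agrees with $c_1$ on the second homology of each of the three pieces. Since the pieces and $X$ have trivial first homology, $c$ is a class in $H^2(X)$ that restricts to their first Chern classes. Hence the contact structures to be glued have equal Euler classes. Since $p$ is odd, they have the same spin$^c$ structure. They are tight, so they are isotopic \cite{Hon}.

The circles $p\mu+\lambda$ over a horizontal segment from the first edge to the last form a symplectic sphere of square zero. It misses $W$, $W'$, $C$, $\sigma$ and the $\tau_j$, and meets $\hF$ in $p$ points. This determines its class.
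\end{proof}

\subsection{Exceptional spheres}

We use standard facts about holomorphic spheres in dimension four, namely positivity of intersections, adjunction, automatic transversality and Gromov compactness; see \cite{Wen}. A class is \textbf{exceptional} if it contains a symplectic sphere of square $-1$. An exceptional class has a possibly reducible genus zero representative for every tame almost complex structure. Distinct exceptional classes have nonnegative intersection number.

\begin{lemma}\label{exc}
Let $S'\subset X$ be a symplectic sphere of square zero. If $A^2=-1$, $c_1(A)=1$ and $A\cdot S'\in\{0,1\}$, then $A$ is exceptional.
\end{lemma}
\begin{proof}
By \cite{McD}, the manifold $X$ is a blow-up of a Hirzebruch surface with fiber $S'$. Take a standard basis $S',B,e_1,e_2,\dots$, where $B$ is a section of square $-1$. The solutions with $A\cdot S'=0$ are $e_i$ and $S'-e_i$. The solutions with $A\cdot S'=1$ are $B+kS'-e_{i_1}-\dots-e_{i_{2k}}$, with distinct indices. All of these are classes of $(-1)$-curves on a generic complex blow-up.
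\end{proof}

On the neck, fix an $x$-invariant compatible almost complex structure for which $f$ is holomorphic and which sends $\partial_x$ into the kernel of $\Omega$ in $T\hM$. Then $\sigma$ is holomorphic there. Let $\cD$ be a collection of symplectic spheres that meet orthogonally and positively, of which only $\sigma$ enters the neck. Let $\cJ(\cD)$ be the space of compatible almost complex structures on $X$ that extend the fixed one and make every sphere of $\cD$ holomorphic. It is nonempty and connected.

\begin{lemma}\label{emb}
Suppose $A$ is exceptional and has nonnegative intersection with every sphere of $\cD$. If $J\in\cJ(\cD)$ is generic, or is an interior point of a generic path, then $A$ contains an embedded $J$-holomorphic sphere.
\end{lemma}
\begin{proof}
Since $g>0$, no holomorphic sphere lies in the neck. So every simple sphere outside $\cD$ passes through the region where $J$ can be varied. By genericity it has $c_1\ge1$, and if its square is negative, it is an embedded exceptional sphere. Some component of a representative of $A$ pairs negatively with $A$. This component has negative square and is not in $\cD$. So it is exceptional, and its class must be $A$.
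\end{proof}

Let $\cD_0$ consist of the spheres
\[D_1,\ D_3,\dots,D_{n-1},\qquad D'_1,\dots,D'_{n'-1},\qquad C,\ \sigma,\ \tau_1,\dots,\tau_{p-1}.\]
The next lemma is where we use the absence of fixed points.

\begin{lemma}\label{P}
After enlarging the polygon, there is a symplectic sphere $P$ in the class $D'_{n'}-\epsilon_p$. It lies to the right of the neck and meets $\cD_0$ transversely and positively.
\end{lemma}
\begin{proof}
Since $D'_{n'}\cdot S=1$, Lemmas \ref{exc} and \ref{emb} give a holomorphic sphere $P'$ in the class $D'_{n'}$ for generic $J\in\cJ(\cD_0)$. It misses $\sigma$ and the $\tau_j$. Since $P'\cdot\hF=1$, it meets the neck in a section. Lengthening the neck increases the area of $P'$ by exactly the added length. So the integral of $\Omega$ over the section, which is its Floer energy, is bounded independently of $\ell$. For large $\ell$, some slice $\gamma=P'\cap\{x=x_0\}$ is therefore $C^0$-close to the orbit of a fixed point. All fixed points lie outside the interior of $F$. Hence $\gamma$ lies in a solid torus with core $\sigma\cap\{x=x_0\}$, and is isotopic, through sections missing $\sigma$, to a linear curve $\mu+j\lambda$.

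We claim that $j=0$. Let $P'_-$ and $\sigma_-$ be the disks to the left of $x_0$. Closing up inside the solid torus, their difference is a class in $H_2(\{x\le x_0\})=\Gamma\oplus\Z\hF$. It is orthogonal to $\Gamma$, so it equals $k\hF$ for some $k$. Frame the solid torus by $\mu$. Then $\sigma_-$ has relative square $0$ and relative Chern number $1$. So $P'_-$ has relative square $2k$ and relative Chern number $1+k(2-2g)$. Adjunction for the embedded disk $P'_-$ gives $k(2-2g)=2k$, so $k=0$. It follows that $P'_-$ and $\sigma_-$ have intersection number $\pm j$. They are disjoint, which proves the claim.

Keep only the part of $P'$ to the right of $x_0$, and enlarge the polygon upwards and to the left. Extend this disk to the left by the trace of a slow isotopy, so that it is symplectic and ends with the circles $\mu$ over a horizontal segment. Continue the segment as a path along which $x$ decreases, until it merges with the last edge, and follow this edge to its corner with the edge of $\tau_{p-1}$. The circles $\mu$ over this path complete the disk to a sphere $P$. It is symplectic because the moment $x$ of $\mu$ is strictly monotone. It is smooth if the path merges with the edge to infinite order. We take the new neck to the left of $P$. The class of $P$ is determined by its intersections with $H_2(W')$, $\Gamma$, $\hF$, $\sigma$ and the $\tau_j$.
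\end{proof}

From now on $\cD=\cD_0\cup\{P\}$, and the neck is again written as $[-\ell,\ell]\times\hM$, with $\ell>1$. By (\ref{mprime}) and (\ref{classes}),
\begin{equation}\label{rightF}
\hF=(r+s)D'_0+\big(\text{a combination of }D'_1,\dots,D'_{n'-1},\ P,\ \tau_1,\dots,\tau_{p-1}\big).
\end{equation}

\section{Parallel braids}\label{s6}

Consider the classes
\[R=H-E_1,\qquad G_2=R-E_2,\qquad G_3=R-E_3,\qquad G_\infty=R-E'_1.\]
We have $R^2=0$, $R\cdot C=s$, $R\cdot D_1=1$ and $R\cdot\hF=r+s$. The classes $G_2$ and $G_3$ have intersection $r+s$ with $\hF$. They are orthogonal to $S$, to each other, and to every sphere of $\cD$, except that $G_3\cdot D_3=1$. The class $G_\infty$ has intersection $r$ with $\hF$. It has intersection one with $D_1$ and with $D'_1$, and is orthogonal to the rest of $\cD$. Moreover,
\begin{equation}\label{fibers}
R=G_2+D_0+E_0=G_3+\sum_{i\ge3}(b_i-a_i)D_i,\qquad G_3=G_2+D_2.
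\end{equation}

\begin{lemma}\label{five}
The classes $G_2$, $G_3$, $D_n$, $E_0$ and $E_2$ are exceptional, and $R$ contains a symplectic sphere.
\end{lemma}
\begin{proof}
For the first three classes, apply Lemma \ref{exc} with $S'=S$. By Lemma \ref{emb}, there is a chain of symplectic spheres in the classes $G_3,D_3,\dots,D_n$. Make it holomorphic for an almost complex structure that is integrable nearby, and contract $D_n,\dots,D_3$. The image of $G_3$ is an embedded sphere of square zero, so it moves in a local foliation. A nearby leaf lifts to a holomorphic sphere in $X$ in the class $R$. Now apply Lemma \ref{exc} with $S'=R$ to $E_0$ and $E_2$.
\end{proof}

A \textbf{braid} is a knot in $\hM$ that is transverse to the fibers and misses $\sigma$. Two disjoint braids are \textbf{parallel} if one of them is isotopic, through braids missing the other, to a longitude of a thin tube around the other.

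\begin{lemma}\label{conn}
Let $J$ be a tame almost complex structure for which $f$ and the spheres of $\cD$ are holomorphic. Let $G$ be an embedded holomorphic sphere in the class $G_2$, $G_3$ or $G_\infty$. Suppose some collection of holomorphic spheres represents a basis of $\Gamma$, and its union meets $G$ in one point. Then $G$ meets the neck in an annulus on which $f$ is a covering. In particular, $G\cap\{x=0\}$ is a braid.
\end{lemma}
\begin{proof}
Cut $G$ along a regular level of $x$ in the neck. Since $f$ is holomorphic, every piece has positive intersection with a fiber $\hF$ on its side of the level. Call this number the degree of the piece.

The spheres of the basis have zero intersection with $\hF$, so they miss the neck. They lie to its left, since classes on the right are orthogonal to $\Gamma$. The relation $\hF=C+m$ holds in the homology of the left side, and $G$ misses $C$. So every left piece meets a sphere of the basis. Hence there is only one left piece.

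The relation (\ref{rightF}) holds in the homology of the right side. So the degree of a right piece that misses $\cD$ is a positive multiple of $r+s$. For $G_2$ and $G_3$, all right pieces miss $\cD$, and their total degree is $r+s$. For $G_\infty$, only one right piece meets $\cD$, and the total degree is $r$. In each case there is only one right piece.

Since $G$ is a sphere, every regular level meets it in a single circle. So the part of $G$ between two regular levels is an annulus, and $f$ has no branch point on it by the Riemann--Hurwitz formula.
\end{proof}

Choose generic structures $J_0\in\cJ(\cD\cup\{D_0\})$ and $J_1\in\cJ(\cD\cup\{D_2\})$. By Lemma \ref{emb}, the classes $G_2,G_3,D_n,E_0$ contain embedded $J_0$-holomorphic spheres.

\begin{proposition}\label{parallel}
The $J_0$-holomorphic spheres $G_2$ and $G_3$ meet $\{x=0\}$ in parallel braids.
\end{proposition}
\begin{proof}
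Join $J_0$ to $J_1$ by a generic path $J_t$ in $\cJ(\cD)$. By Lemmas \ref{emb} and \ref{five}, there are embedded $J_t$-holomorphic spheres $G_2^t$ for $t\in[0,1]$ and $G_3^t$ for $t\in[0,1)$. There are also embedded $J_t$-holomorphic spheres in the classes $E_0,D_1,D_3,\dots,D_n$, and in the class
\[D_0\ \ (t=0),\qquad E_2\ \ (0<t<1),\qquad D_2\ \ (t=1).\]
In each case these form a basis of $\Gamma$. The sphere $G^t_2$ meets the last sphere once and misses the others. For $t<1$, the sphere $G_3^t$ meets $D_3$ once and misses the others. So Lemma \ref{conn} applies. The spheres vary smoothly by automatic transversality, and they are disjoint. Hence their slices form an isotopy of a pair of disjoint braids for $t\in[0,1)$.

Any $J_1$-holomorphic curve in the class $G_3$ contains $D_2$, because $G_3\cdot D_2=-1$. The remainder has class $G_2$, so it is $G_2^1$. By Gromov compactness, as $t\to1$, both $G^t_2$ and $G^t_3$ converge in the neck to $G_2^1$ with multiplicity one. So for $t$ close to $1$, the two braids are disjoint sections of a thin tube around the braid of $G^1_2$. Such braids are parallel.
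\end{proof}

\begin{remark}\label{why}
This is the step that needs $r>2s$. If $s<r<2s$, then $m_3<s$, and the natural pair of classes is $R-E_2$ and $R-E_0$. The second one meets both $D_1$ and $E_0$. Thus Lemma \ref{conn} does not apply to it, and its braid might split and recombine during the deformation.
\end{remark}

\section{The ribbon concordance}\label{s7}

Let $\cD^+=\cD\cup\{D_0,D_n,E_0,G_2,G_3\}$, where the last four spheres are the $J_0$-holomorphic ones.

\begin{lemma}\label{ruling}
Suppose $J$ is tame and the spheres of $\cD^+$ are holomorphic. Then the $J$-holomorphic curves in the class $R$ are the fibers of a continuous map $\pi\colon X\to S^2$. It is a smooth sphere bundle away from three reducible fibers, whose components are
\begin{align*}
\pi^{-1}(z_2)&:\quad G_2,\ D_0,\ E_0,\\
\pi^{-1}(z_3)&:\quad G_3,\ D_3,\dots,D_n,\\
\pi^{-1}(z_\infty)&:\quad G_\infty,\ D'_1,\dots,D'_{n'-1},\ P,\ \tau_1,\dots,\tau_{p-1},\ \sigma.
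\end{align*}
The sphere $D_1$ is a section. The map $\pi|_C$ has degree $s$. It is totally ramified over $z_3$ and $z_\infty$, and unramified elsewhere.
\end{lemma}
\begin{proof}
By (\ref{fibers}), the class $R$ is represented by a holomorphic curve whose components are all orthogonal to $R$. So $R$ has nonnegative intersection with every holomorphic curve. It is the class of a sphere of square zero by Lemma \ref{five}. For such a class and any tame $J$, the curves in the class are the fibers of a map to $S^2$, and each is a smooth sphere or a tree of smooth spheres \cite{McD,Zha}.

Every irreducible curve orthogonal to $R$ lies in a fiber. The first two fibers are given by (\ref{fibers}). The spheres listed after $G_\infty$ form a connected curve, so they lie in one fiber. This fiber has at least one more component, since their classes do not involve $H$. The sum over all fibers of the number of components minus one is $b_2(X)-2=2n+p-1$. Our three fibers already contribute $2$, $n-2$ and at least $n+p-1$. So there are no other reducible fibers, and the third has exactly one more component.

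The known components of the third fiber contract to a point. So the class of the remaining one is $R-E'_1$, minus possibly some further classes $E'_j$ or $\epsilon_j$. The sphere $C$ is orthogonal to $R-E'_1$ and positive on all of these further classes. Hence the class is $G_\infty$.

By positivity of intersections, $\pi|_C$ is a branched cover of degree $R\cdot C=s$. The sphere $C$ meets the fibers over $z_3$ and $z_\infty$ only at the points $C\cap D_n$ and $C\cap\sigma$. The Riemann--Hurwitz formula excludes further ramification.
\end{proof}

In particular, $C$ meets $E_0$ in $s$ distinct points, and all singular points of the union of $\cD^+$ are transverse double points. After a small isotopy outside the neck, we may assume that $J_0$ is integrable near $D_0,D_1,D_3,\dots,D_n$ and $E_0$.

\begin{lemma}\label{pinch}
We can change $\omega$, $J_0$ and $G_2$ inside the neck, keeping $f$ and $\cD^+$ holomorphic, so that the following holds. There is a closed disk $\Delta\subset S^2-\{z_\infty\}$, with $z_2$ and $z_3$ in its interior, such that every fiber of $\pi$ over $\Delta$ meets $\{x=0\}$ transversely in one circle.
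\end{lemma}
\begin{proof}
Over $|x|\le1$, foliate a thin tube around $G_3$ by parallel annuli transverse to the fibers of $f$, using the longitude given by Proposition \ref{parallel}. By running the isotopy of braids forwards and then backwards along the neck, we can isotope $G_2$ so that over $|x|\le1$ it is the annulus at distance $\delta$ from $G_3$. Call the result $G_2^\delta$. It is transverse to the fibers of $f$ and misses $G_3$ and $\sigma$. The family $G_2^\delta$ extends smoothly to $\delta=0$.

Fix the complex structures on the fibers of $f$. The almost complex structures on the neck that make $f$ holomorphic are then the sections of an affine bundle. Requiring a multisection to be holomorphic prescribes the value along it. So there are structures $J^\delta$ making $G_2^\delta$, $G_3$ and $\sigma$ holomorphic, which are uniformly bounded in $C^0$ and equal $J_0$ outside a fixed compact part of the interior of the neck. Over $|x|\le1$, we choose them independent of $\delta$ by making all the parallel annuli holomorphic. They are all tamed by one form $\omega+\chi(x)\,dx\wedge d\theta$, where $\chi$ is a large bump function.

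Let $\alpha_\delta$ be a segment of length $\delta$ from $G_3$ to $G_2^\delta$, in a fiber of $f$ at $x=0$. We claim that for small $\delta$, every $J^\delta$-holomorphic fiber of $\pi$ through $\alpha_\delta$ meets $\{x=0\}$ transversely in one circle. This is clear at the endpoints. Consider a sequence of fibers through interior points, with $\delta\to0$. Their areas are bounded. By \cite[Proposition 3.3]{Tau}, a subsequence converges over $|x|<1$, as currents and as sets, to a holomorphic curve through a point of $G_3$.

The fibers miss $G_3$, so the limit has no isolated intersection with it. Hence the limit contains the annulus $G_3\cap\{|x|<1\}$. This annulus already has degree $r+s=R\cdot\hF$. So it has multiplicity one, and any other component is a fiber of $f$. In particular the limit does not contain $\sigma$, so the curves in the sequence eventually miss $\sigma$. A fiber of $f$ in the limit would force them to meet $\sigma$. Thus the limit is just the annulus. Near $x=0$, the curves in the sequence are therefore eventually sections of the tube. This proves the claim.

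Fix a small $\delta$. Contract $E_0,D_0$ and $D_n,\dots,D_3$. The fibers over $z_2$ and $z_3$ become embedded spheres of square zero, so $\pi$ becomes a smooth bundle over $S^2-\{z_\infty\}$. The values whose fibers meet $\{x=0\}$ transversely in one circle thus form an open set. It contains the path $\pi(\alpha_\delta)$ from $z_3$ to $z_2$, and hence a disk $\Delta$ as required.
\end{proof}

Let $X_-$ be the part of $X$ to the left of $\{x=0\}$. Removing a neighborhood of the disk $\sigma\cap X_-$ leaves $B=W\cup-V$. The boundary of $B$ is $Y$, and $C\cap B$ is a disk bounded by $K$. Put
\[\Pi=\pi^{-1}(\Delta)\cap X_-.\]
Let $B_0$ be the union of $\Pi$ and a thin tubular neighborhood of $D_1$, pushed slightly into the interior of $B$.

\begin{lemma}\label{bottom}
The manifold $B_0$ is a blown-up 4-ball with $H_2(B_0)=\Gamma$. The surface $C\cap B_0$ is a disk, and its boundary is the knot $T_e\subset\partial B_0=S^3$ for some arc $e$.
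\end{lemma}
\begin{proof}
Contract $E_0,D_0$ and $D_n,\dots,D_3$. By Lemma \ref{pinch}, $\Pi$ becomes a bundle of disks over $\Delta$. The section $D_1$ becomes a sphere in the class $E_1$, of square $-1$. So $B_0$ becomes a disk bundle of Euler number $-1$, whose fibers have been enlarged over $\Delta$. This proves the first statement. The boundary of $B_0$ consists of a bundle of annuli over $\partial\Delta$ and two solid tori, whose cores are Hopf fibers. By Lemma \ref{ruling}, the surface $C\cap B_0$ is a disk, and its boundary is a closed $s$-braid in the bundle of annuli.

This braid is the product of two local monodromies. We compute them in a trivialization of the disk bundle over $\Delta$ in which $E_1$ is the zero section. Let $u$ and $v$ be local coordinates on the base and the fiber.

Over $z_2$, the curve $C$ originally met $E_0$ transversely in $s$ points. After the two contractions it has $s$ smooth branches, modeled on $v=u+\gamma_ku^2$ with distinct constants $\gamma_k$. The monodromy is a full rotation about the zero section, followed by a positive full twist along a disk in the annulus that contains all $s$ points.

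Over $z_3$, the curve $C$ has one branch. It meets the fiber with multiplicity $s$. Since $C\cdot E_1=r$, it meets the section with multiplicity $r-s$. These numbers are coprime, so the monodromy is the rotation of $s$ equally spaced points through the angle $2\pi(r-s)/s$.

The product is therefore the rotation through $2\pi r/s$, followed by a positive full twist along some disk in the annulus that contains all $s$ points. Such a disk is the complement of an arc $e$. The closure of the rotation alone is the boundary of the curve $(u,v)=(t^s,t^r)$. After contracting $E_1$, this curve is $(v,uv)=(t^r,t^{r+s})$, so the closure is $T(r,r+s)$, placed as in Section \ref{s3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ribbon}]
By Lemma \ref{bottom}, the manifold $B-\operatorname{int}B_0$ is a homology cobordism from $S^3$ to $Y$, and $C$ meets it in an annulus from $T_e$ to $K$. The complement $Z$ of this annulus is a homology cobordism from the complement of $T_e$ to $M$. It matches meridians and longitudes, and hence the slopes $p$. It remains to find the cell structure.

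By Lemma \ref{conn}, applied with the basis $D_0,D_1,D_3,\dots,D_n,E_0$, the surface $G_\infty\cap X_-$ is a disk. It meets $D_1$ once and misses $C$. So it gives an annulus in $Z$ from one of the two Hopf fibers to $M$. The other Hopf fiber is joined to $M$ by the trace of the push of $B_0$ into the interior. The complement of these two annuli in $Z$ is homotopy equivalent to
\[U=X_--\big(\pi^{-1}(\operatorname{int}\Delta)\cup\pi^{-1}(z_\infty)\cup C\cup D_1\big),\]
and its lower end corresponds to $U_0=U\cap\pi^{-1}(\partial\Delta)$. Gluing the two annuli back is a Dehn filling of the cobordism. So it suffices to show that $U$ is obtained from $U_0$ by attaching cells of dimension at most two.

We first perturb the boundary of $X_-$. Choose a thin tube in $\hM$ around the braid of $G_3$, lying over the interior of $\Delta$. Every fiber $\hF$ meets this tube. So there is a function $\varphi$ on $\hM$ that is strictly subharmonic on each fiber outside the tube. Since $f$ is holomorphic, $x$ is pluriharmonic. For small $\eta>0$, put $\rho=x+\eta\varphi$. Then the hypersurface $\{\rho=0\}$ is strictly pseudoconvex outside the tube. We use it as the boundary of $X_-$. It is still transverse to $G_\infty$, to $\sigma$ and to the fibers over $\Delta$, so the topology of $(U,U_0)$ is unchanged.

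Identify $S^2-\operatorname{int}\Delta-\{z_\infty\}$ with $[0,\infty)\times S^1$, and let $h$ be the composition of $\pi$ with the first coordinate. On the part of $X_-$ over this cylinder, $h$ is proper and has no critical points. By Lemma \ref{ruling}, its restrictions to $C$ and $D_1$ have no critical points either. These two surfaces miss $\{\rho=0\}$, and we may choose a gradient-like vector field tangent to them. After a generic perturbation of $\varphi$, the restriction of $h$ to $\{\rho=0\}$ is a Morse function.

By Morse theory on manifolds with boundary, the homotopy type of the sublevel sets of $h$ in $U$ changes only at points of $\{\rho=0\}$ where $dh=-k\,d\rho$ with $k>0$. At such a point we attach a cell whose dimension is the index of the Hessian of $h+k\rho$ on the tangent space of $\{\rho=0\}$. The fiber of $\pi$ through the point is a holomorphic curve tangent to this hypersurface. Along it, $h$ is constant, and $\rho$ has positive Laplacian at the point by strict pseudoconvexity. So the Hessian has a positive direction, and the index is at most two.
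\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fill the cobordism of Proposition \ref{ribbon} along the slope $p$. We get a ribbon cobordism from $S^3_p(T_e)$ to $L$. By Lemma \ref{gordon}(i), the group $\pi_1(S^3_p(T_e))$ embeds in a quotient of $\Z/p$. So $S^3_p(T_e)$ is a lens space by geometrization. By Proposition \ref{radial}, the arc $e$ is radial, and $T_e$ is fibered of genus $g$. By Lemma \ref{gordon}(ii), the pair $(L,K^*)$ is diffeomorphic to $S^3_p(T_e)$ with its dual knot.

The latter pair does not depend on $K^*$, and the same argument applies to $K^*_{r,s}$. So a diffeomorphism of $L$ takes $K^*_{r,s}$ to $K^*$. Since the Heegaard torus of $L$ is unique up to isotopy \cite{Bon}, the knot $K^*$ is simple. Homologous simple knots are isotopic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{berge}]
By \cite{Gre}, we have $2g(K)-1<p$. So the dual knot is Floer simple \cite{Hed,Ras}, and Theorem \ref{main} identifies it with $K^*_{r,s}$. We get an orientation-preserving diffeomorphism between the complements of $K$ and $K_{r,s}$ that preserves the slopes $0$ and $p$. Since $p>2$, it preserves the meridian, so the knots are isotopic.

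For the last statement, suppose $S^3_p(K)\cong L_{r,s}$ as oriented manifolds. The class of the dual knot is $k[K^*_{r,s}]$ for some $k$, and comparing self-linking numbers gives $k^2\equiv1\pmod p$. If $p$ is an odd prime power, then $k\equiv\pm1$.
\end{proof}

\end{document}
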